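\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fix}{\mathrm{Fix}}

\begin{document}
\title{Plane tilings with highly symmetric tiles, \\ and Burnside's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Danzer, Gr\"unbaum and Shephard asked whether all tiles of a plane tiling can have a non-crystallographic rotational symmetry. We prove that there is an absolute constant $N$ such that no finite set of piecewise smooth topological discs, each with a rotational symmetry of order at least $N$, tiles the plane, periodically or otherwise. The proof uses the iterated small cancellation theory developed for Burnside's problem. The five-fold case remains open.
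\end{abstract}

\section{Introduction}

A \textit{tile} is a closed topological disc in the Euclidean plane, and a \textit{tiling} is a locally finite family of tiles that cover the plane and have disjoint interiors. A tile is \textit{$n$-fold symmetric} if some rotation of order $n$ maps it onto itself. This rotation need not respect the other tiles.

The three regular tilings show that all tiles can be $n$-fold symmetric when $n = 2, 3, 4$ or $6$. These are the orders allowed by the crystallographic restriction. However, that restriction concerns the symmetries of a periodic tiling as a whole, and it does not apply to the symmetries of individual tiles.

Kepler's well-known pattern of pentagons, pentagrams and decagons comes close to having only five-fold symmetric tiles, but some of its decagons are fused in pairs. Danzer, Gr\"unbaum and Shephard \cite{DGS} asked whether such a tiling exists. It does if the tiles may grow without bound, so the problem concerns tiles of bounded size; see also \cite{CFG}. Kaplan \cite{Kaplan} discusses the version with finitely many shapes, which makes sense for every order of symmetry.

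\begin{quest}\label{q:main}
For which $n$ can the plane be tiled by congruent copies of finitely many shapes, each of which is $n$-fold symmetric?
\end{quest}

As far as we know, no value of $n$ has been ruled out before, even for arbitrary finite sets of polygons. We rule out all but finitely many values for piecewise smooth shapes. Here \textit{piecewise smooth} means bounded by finitely many regular $C^1$ arcs.

\begin{teo}\label{thm:finite}
There is an absolute constant $N$ with the following property. If the plane is tiled by congruent copies of finitely many piecewise smooth shapes, then at least one of the shapes has no rotational symmetry of order $n \geq N$.
\end{teo}

The constant does not depend on the number or the complexity of the shapes. The tiling need not be periodic or edge-to-edge, and the tiles may occur in infinitely many orientations.

We deduce this from a statement that allows infinitely many shapes. An injective arc $\sigma$ is \textit{$\theta$-flat} if all vectors $\sigma(t)-\sigma(s)$, $s<t$, make an angle at most $\theta$ with one fixed direction. A tiling is \textit{$\theta$-regular} if, for some integer $M$, every tile has diameter at most $M$, the boundary of every tile can be cut into at most $M$ arcs that are $\theta$-flat, and every disc of radius $1$ meets at most $M$ tiles.

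\begin{teo}\label{thm:main}
There are absolute constants $N$ and $\theta>0$ such that every $\theta$-regular tiling contains a tile with no rotational symmetry of order $n\geq N$.
\end{teo}

A tiling with finitely many piecewise smooth shapes is $\theta$-regular for every $\theta>0$, so Theorem~\ref{thm:finite} follows. Theorem~\ref{thm:main} also applies if the diameters are bounded above, the inradii are bounded below, and the boundaries have bounded total absolute curvature, as they do for convex tiles.

These results do not answer Question~\ref{q:main} for small $n$, and in particular not for $n=5$. We have not computed $N$, which is very large.

The link with Burnside's problem is as follows. We read tile boundaries as elements of a group, in the spirit of Conway and Lagarias \cite{CL}. The boundary of an $n$-fold symmetric tile is then an $n$-th power. Since the work of Novikov and Adian \cite{NA} and Ol'shanskii \cite{Ol}, relations of the form $w^n=1$ with $n$ large have been known to preserve negative curvature. We impose such relations in a way that retains a map back to the plane. A tiling then gives a quasi-isometric copy of $\R^2$ in a Gromov hyperbolic space, which is impossible.

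The induction follows the scheme of Delzant and Gromov \cite{DG}, as developed by Coulon \cite{C14,C16,C18}. Our commutator and lifting arguments are modelled on theirs. Their periodic quotients do not retain a map to the plane, so we quote only the one-step small cancellation theorem and carry out the induction in full. The map to the plane also removes the usual difficulties with even exponents.

The proof of Theorem~\ref{thm:main} is completed in Section~\ref{s:tilings}. It uses a first hyperbolic space built in Section~\ref{s:first} and the inductive step of Section~\ref{s:step}.

\section{Hyperbolic spaces and small cancellation}

\subsection{Standard facts}

Let $X$ be a length space that is $\delta$-hyperbolic in the sense of the four-point condition. We write $|x-y|$ for the distance, and $[x,y]$ for a path of length at most $|x-y|+\delta$. For an isometry $g$, put
$$\ell(g)=\lim_{k\to\infty}|x-g^kx|/k, \qquad \Fix(g,d)=\{x : |x-gx|\leq d\}.$$
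We call $g$ \textit{loxodromic} if $\ell(g)>0$. There is an absolute constant $c\geq 20$ for which the following standard facts hold; see \cite{CDP} and \cite[Sections 2--3]{C16}.

\begin{itemize}
\item[(H1)] The set $\Fix(g,\ell(g)+c\delta)$ is non-empty, and $\ell(g)\geq |x-g^2x|-|x-gx|-2\delta$ for all $x$.

\item[(H2)] If $x,y\in\Fix(g,d)$, then $[x,y]\subset\Fix(g,d+c\delta)$.

\item[(H3)] Let $d\geq\delta$, let $x,y\in \Fix(g,d)\cap\Fix(g',d)$, and let $z\in[x,y]$ be at distance at least $cd$ from $x$ and $y$. Then $z$ is moved at most $c\delta$ by the commutator $k=[g,g']$, by $gkg^{-1}$ and by $g'kg'^{-1}$. The same holds for $g$ itself if $g$ is not loxodromic.

\item[(H4)] A loxodromic isometry $u$ has two endpoints at infinity, joined by a $(1,c\delta)$-quasi-geodesic line $L_u$. Its \textit{cylinder} $Y_u$ is a strongly quasi-convex set at Hausdorff distance at most $c\delta$ from $L_u$, determined equivariantly by the pair of endpoints. Each set $\Fix(u,d)$ lies within bounded distance of $Y_u$.

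\item[(H5)] On the group of isometries fixing both endpoints of $u$, the signed stable translation length $t$ is a homogeneous quasimorphism with $|t|=\ell$. Hence it is a homomorphism on solvable subgroups. An element $g$ of this group moves the points of $L_u\cup Y_u$ at most $\ell(g)+c\delta$, and a commutator of two such elements moves them at most $c\delta$. An isometry that swaps the endpoints is not loxodromic, and conjugation by it changes the sign of $t$.

\item[(H6)] The projection $b\colon X\to\R$ to the parameter of $L_u$ satisfies $|b(x)-b(y)|\leq|x-y|+c\delta$ and $|b(u^kx)-b(x)-k\,t(u)|\leq c\delta$. If $b(Y_{u'})$ has diameter greater than $D+c\delta$, where $D>0$, then two points of $L_u$ at distance at least $D$ lie within $c\delta$ of $Y_{u'}$.
\end{itemize}

\subsection{The cone-off}

Let a group $G$ act on $X$ by isometries. Let $\mathcal Q$ be a $G$-invariant family of pairs $(H,Y)$, where $Y\subset X$ is strongly quasi-convex and $H$ is a normal subgroup of the stabiliser of $Y$ acting coboundedly on $Y$. The \textit{cone-off} $\dot X$ is the length space obtained by attaching a hyperbolic cone $Z(Y)$ of radius $\rho$ along each $Y$. We use the following properties of this construction \cite[Section 4]{C16}.

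The components of $\dot X\setminus X$ are the \textit{open cones} $Z(Y)\setminus Y$. Each is the open ball of radius $\rho$ about its apex. The \textit{depth} of a point is its distance from $X$. A point of a cone at distance $r>0$ from the apex has depth $\rho-r$, which is also the distance to its radial projection in $Y$. For $x,y\in X$ we have $|x-y|_{\dot X}\leq|x-y|_X$, and
\begin{equation}\label{eq:sinh}
|x-y|_X\leq \pi\sinh |x-y|_{\dot X} \qquad\text{whenever } |x-y|_{\dot X}<2\rho .
\end{equation}

Let $K$ be the normal subgroup generated by all the groups $H$. Put $\bar G=G/K$ and $\bar X=\dot X/K$, with the quotient metric. The next theorem goes back to \cite{DG}. For this form of it, see \cite{C14,C18} or \cite[Theorem 4.12]{CSW}. No properness is assumed.

\begin{teo}[Small cancellation theorem]\label{thm:sc}
There are absolute constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$, and for each $\rho\geq\rho_0$ a number $T_0=T_0(\rho)\geq1$, with the following property. Suppose that
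\begin{itemize}
\item[i.] $X$ is $\delta$-hyperbolic with $\delta\leq\delta_0$;
\item[ii.] for distinct pairs $(H,Y),(H',Y')\in\mathcal Q$, the $5\delta$-neighbourhoods of $Y$ and $Y'$ meet in a set of diameter at most $\Delta_0$;
\item[iii.] every non-trivial element of every $H$ moves every point of $X$ at least $T_0$.
\end{itemize}
Then $\bar X$ is a $\delta_1$-hyperbolic length space. Moreover, if $x\in\dot X$ is at distance at least $\rho/10$ from all apices, then the projection maps the ball $B(x,\rho/20)$ isometrically onto $B(\bar x,\rho/20)$.
\end{teo}

\subsection{Choice of constants}

We now fix all constants, in the following order. First,
\begin{gather*}
\delta=\max\{\delta_1,4\},\qquad d_1=3c\delta,\qquad d_2=\pi\sinh(5d_1),\qquad A=10c\,d_2,\\
d_3=2+2c(d_2+1),\qquad d_4=2d_3+5 .
\end{gather*}
Choose a positive integer $J$ with $2^J>d_4(d_2+2+3\delta J)$, and put
$$\kappa=\frac{\delta}{2^J(d_2+1)},\qquad \rho=\max\{\rho_0,\ 100\cdot2^J(d_2+2)\}.$$
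Choose $\lambda>0$ with $\lambda\delta\leq\delta_0$ and $\lambda(A+6c^2\delta)\leq\min\{1,\Delta_0\}$. Finally, let
$$T=\frac{T_0(\rho)}{\lambda},\qquad T'=\frac{T}{\kappa\lambda},\qquad N=\lceil4T'\rceil,\qquad \theta=\frac1T .$$
Note that $\lambda\leq1/2$ and $2\leq T\leq T'$.

\section{Hyperbolic models over the plane}

Let $\Gamma$ be the group of orientation-preserving isometries of $\R^2$. A \textit{model} consists of a group $G$ acting by isometries on a $\delta$-hyperbolic length space $X$, a homomorphism $h\colon G\to\Gamma$, and an $h$-equivariant coarsely Lipschitz map $\varphi\colon X\to\R^2$, subject to three conditions.

\begin{itemize}
\item[(M1)] If $|x-y|\geq A$, then any two elements of $G$ that move both $x$ and $y$ at most $c\delta$ commute.
\item[(M2)] If $g\neq1$ is not loxodromic, then $h(g)$ is a non-trivial rotation, and $\Fix(g,d)$ is bounded for every $d$.
\item[(M3)] If $g$ is loxodromic and $h(g)$ has finite order $n\geq N$, then $\ell(g^n)\geq T$.
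\end{itemize}

The Lipschitz constants of $\varphi$ may depend on the model, while $\delta$, $A$, $N$ and $T$ do not. Condition (M1) extends to larger displacements.

\begin{lemma}\label{l:margulis}
In a model, let $d\geq\delta$ and $|x-y|\geq A+2cd$. Then any two elements $g,g'$ that move both $x$ and $y$ at most $d$ commute.
\end{lemma}

\begin{proof}
Suppose that $k=[g,g']\neq1$. Since $h(k)$ is a translation, $k$ is loxodromic by (M2). By (H3) and (M1), $k$ commutes with $gkg^{-1}$. Commuting loxodromic elements have the same endpoints, so $g$ preserves the pair of endpoints of $k$.

If $g$ swapped them, it would not be loxodromic. By (H3) and (M1) it would then commute with $k$, giving $t(k)=-t(k)$, which is false. Thus $g$ fixes both endpoints, and so does $g'$.

By (H5), all commutators in $\langle g,g'\rangle$ move the points of $L_k$ at most $c\delta$. By (M1) they commute with one another. Hence $\langle g,g'\rangle$ is metabelian and $t$ is a homomorphism on it. Then $t(k)=0$, a contradiction.
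\end{proof}

\begin{lemma}\label{l:axis}
In a model, let $u$ be loxodromic, with $h(u)$ of finite order $n\geq N$. Let $E_u$ be the stabiliser of $Y_u$, and let $H_u=E_u\cap\ker h$.
\begin{itemize}
\item[(a)] The group $E_u$ is abelian, its non-trivial elements are loxodromic with cylinder $Y_u$, and $h(E_u)$ consists of rotations about one centre.
\item[(b)] Every non-trivial $\eta\in H_u$ satisfies $\ell(\eta)\geq T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E^+\subset E_u$ be the subgroup fixing both endpoints of $u$. Each of its elements has bounded displacement on $L_u$. So $E^+$ is abelian by Lemma~\ref{l:margulis}, and its non-trivial elements are loxodromic by (M2). Thus $t\colon E^+\to\R$ is an injective homomorphism.

If $g\in E_u$ swapped the endpoints, then $t(u\cdot gug^{-1})=0$, and so $u\cdot gug^{-1}=1$. But the rotation angle of $h(u\cdot gug^{-1})$ is twice that of $h(u)$, and this is non-zero modulo $2\pi$ because $n>2$. Hence $E_u=E^+$. Every element of $h(E_u)$ commutes with $h(u)$, and so fixes its centre. This proves (a).

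For (b), suppose first that $t(u)/t(\eta)$ is rational. Then $\langle u,\eta\rangle$ is cyclic, generated by some $u_0$, and $h(u_0)$ has order $n$. Thus $\eta$ is a non-trivial power of $u_0^n$, and (M3) gives $\ell(\eta)\geq T$.

If the ratio were irrational, then $t(\langle u^n,\eta\rangle)$ would be dense in $\R$. The coset $u\langle u^n,\eta\rangle$ would contain an element $g$ with $\ell(g)<T/n$. As $h(g)=h(u)$, this element is non-trivial and hence loxodromic, contrary to (M3).
\end{proof}

\section{The tree of plane paths}\label{s:first}

In this section a \textit{path} is a concatenation of finitely many $\theta$-flat arcs in $\R^2$, parametrised by arc length. Constant paths are allowed. Since $\theta\leq1/2$, the length of a $\theta$-flat arc is at most twice its diameter.

A path is \textit{reduced} if it never immediately retraces a non-constant subpath. If a reduced path $\alpha$ ends where a reduced path $\beta$ begins, we form $\alpha\beta$ by concatenating them and cancelling the longest common initial segment of $\alpha^{-1}$ and $\beta$. This product is reduced, and it is associative by the same check as for words in a free group.

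Fix a point $o\in\R^2$. Let $\mathcal R$ be the set of reduced paths starting at $o$, with the distance from $\alpha$ to $\beta$ equal to the length of $\alpha^{-1}\beta$. This is an $\R$-tree; compare the similar construction of Berestovskii and Plaut \cite{BP}. The endpoint map $\varphi_0\colon\mathcal R\to\R^2$ sends the segment from $\alpha$ to $\beta$ to the path $\alpha^{-1}\beta$.

Let $G_0$ be the set of pairs $(\gamma,f)$, where $f\in\Gamma$ and $\gamma$ is a reduced path from $o$ to $f(o)$. The formulas
$$(\gamma,f)(\gamma',f')=(\gamma\, f(\gamma'),\,ff'),\qquad (\gamma,f)\cdot\alpha=\gamma\, f(\alpha),\qquad h_0(\gamma,f)=f$$
make $G_0$ a group acting isometrically on $\mathcal R$, and $\varphi_0$ is $h_0$-equivariant. The kernel of $h_0$ is the group of reduced loops at $o$, and it acts freely.

If $g\in G_0$ fixes a non-degenerate segment pointwise, then $h_0(g)$ fixes two distinct points of the plane. So $h_0(g)=1$, and therefore $g=1$.

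Call a segment of $\mathcal R$ \textit{short} if its image is a $\theta$-flat arc of diameter at most $1$. Let $X_0$ be the graph with vertex set $\mathcal R$ in which the ends of every short segment are joined by an edge of length $1$. The group $G_0$ acts on $X_0$, and we extend $\varphi_0$ affinely over the edges.

\begin{prop}\label{p:first}
The data $(G_0,X_0,h_0,\varphi_0)$ form a model.
\end{prop}

\begin{proof}
The map $\varphi_0$ is $1$-Lipschitz. Below, $|x-y|$ is the distance in $X_0$, while segments are taken in $\mathcal R$.

Subsegments of short segments are short. By retracting $\mathcal R$ onto the segment from $x$ to $y$, we see that $|x-y|$ is the least number of short segments into which it can be cut. In particular, this distance does not increase on passing to a subsegment. For $z$ between $x$ and $y$ we have
$$|x-z|+|z-y|-1\leq|x-y|\leq|x-z|+|z-y|.$$
So the Gromov product $(x\cdot y)_w$ lies between $|w-m|-1$ and $|w-m|+1/2$, where $m$ is the median of $w,x,y$ in $\mathcal R$. This gives the four-point condition with constant $3/2$ on the vertices, and with constant at most $4$ on $X_0$.

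\textit{Condition (M2).} If $g$ fixes no point of $\mathcal R$, it translates an axis by some length $s(g)>0$. Short segments have length at most $2$, so $g$ is loxodromic on $X_0$. If $g\neq1$ fixes a point $z$, then $z$ is its only fixed point and lies between $x$ and $gx$ for every $x$. Hence $|x-z|\leq|x-gx|$, and all sets $\Fix(g,d)$ are bounded. Also $h_0(g)$ fixes $\varphi_0(z)$, and it is non-trivial since $\ker h_0$ acts freely.

\textit{Condition (M1).} Passing to nearby vertices, suppose that $g,g'\neq1$ move vertices $x,y$ at most $D=c\delta+1$, where $|x-y|\geq A-1>6D$. By the previous paragraph neither element has a fixed point.

The segment from $x$ to $gx$ contains the projection $x_g$ of $x$ to the axis of $g$, and also contains $gx_g$. So $|x-x_g|\leq D$ and $|x_g-gx_g|\leq D$. Consequently, any two points of the axis at $\mathcal R$-distance at most $s(g)$ are at distance at most $2D$ in $X_0$. The same holds for $y$ and for $g'$.

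The two axes therefore share a segment whose ends are more than $4D$ apart in $X_0$. This segment is longer than $s(g)+s(g')$. Hence a commutator of $g^{\pm1}$ and $g'^{\pm1}$ fixes a non-degenerate segment pointwise, and so $g$ and $g'$ commute.

\textit{Condition (M3).} Let $g$ be loxodromic, let $h_0(g)$ have order $n\geq N$, and let $x$ lie on the axis of $g$. Suppose that a short segment contains $g^jx,\dots,g^{j+r}x$. Their images are distinct points on a $\theta$-flat arc, so $r<n$. Each of the $r$ chords between consecutive images is obtained from the previous one by $h_0(g)$. So their directions differ pairwise by at least $2\pi/n$, and they all lie in an angle of size $2\theta$. Thus $r+1\leq\theta n/\pi+2$. It follows that $\ell(g)\geq(\theta n/\pi+2)^{-1}$, whence
$$\ell(g^n)\geq\left(\frac{\theta}{\pi}+\frac2n\right)^{-1}\geq\left(\frac1{\pi T}+\frac1{2T}\right)^{-1}>T.\qedhere$$
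\end{proof}

\section{Imposing the short relations}\label{s:step}

This section proves the inductive step.

\begin{prop}\label{p:step}
For every model $(G,X,h,\varphi)$ there are a model $(\bar G,\bar X,\bar h,\bar\varphi)$, an epimorphism $G\to\bar G$, and an equivariant $\frac12$-Lipschitz map $X\to\bar X$, whose compositions with $\bar h$ and $\bar\varphi$ are $h$ and $\varphi$ respectively.
\end{prop}

\subsection{The quotient and its map to the plane}

Let $\mathcal U$ be the set of loxodromic $u\in G$ such that $h(u)$ has finite order $n\geq N$ and $\ell(u^n)\leq T'$. Such an element has $\ell(u)\leq T'/N\leq\delta$. Let $\mathcal Q$ consist of the pairs $(H_u,Y_u)$ with $u\in\mathcal U$. We call the corresponding groups $E_u$ the \textit{cone groups}.

By (H5), each $u\in\mathcal U$ moves the $5\delta$-neighbourhood of $Y_u$ at most $3c\delta$. If two such neighbourhoods meet in a set of diameter greater than $A+6c^2\delta$, then the two elements commute by Lemma~\ref{l:margulis}, and so they define the same pair.

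Let $X'$ be $X$ with its metric multiplied by $\lambda$, and write $\ell'=\lambda\ell$. The preceding paragraph, Lemma~\ref{l:axis}(b) and the choice of $\lambda$ and $T$ show that Theorem~\ref{thm:sc} applies to $X'$ and $\mathcal Q$. Let $\dot X$, $K$, $\bar G$ and $\bar X$ be the resulting objects. Then $\bar X$ is $\delta$-hyperbolic, and the natural map $X\to\bar X$ is $\lambda$-Lipschitz. Since $K\subset\ker h$, the homomorphism $h$ descends to $\bar h\colon\bar G\to\Gamma$.

In $X'$ the error term $c\delta$ of (H1)--(H6) becomes $c\lambda\delta\leq1/4$, and Lemma~\ref{l:margulis} gives the following.
\begin{itemize}
\item[$(*)$] If $d\geq1$, then elements of $G$ that move two points of $X'$ at distance at least $1+2cd$ by at most $d$ commute.
\end{itemize}

\begin{lemma}\label{l:extend}
Let $F$ be a map from $\dot X$ to a Euclidean space. Suppose that $|F(x)-F(y)|\leq a$ for $x,y\in X'$ with $|x-y|_{X'}\leq4$. Suppose also that on each open cone $Z(Y)\setminus Y$ the map $F$ is a constant lying within $a'$ of every point of $F(Y)$. Then, for all $p,q\in\dot X$,
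$$|F(p)-F(q)|\leq(a+2a')(|p-q|+1).$$
\end{lemma}

\begin{proof}
It suffices to bound the left side by $a+2a'$ when $p$ and $q$ are joined by a path of length less than $1$. If this path misses $X'$, then $F(p)=F(q)$. Otherwise its first and last points in $X'$ are at $X'$-distance at most $\pi\sinh1<4$ by \eqref{eq:sinh}, and the bound follows.
\end{proof}

For $u\in\mathcal U$ with $h(u)$ of order $n$, the map $\varphi$ is invariant under $u^n$, and $\ell(u^n)\leq T'$. Every point of $Y_u$ is within $T'+O(\delta)$ of any given $\langle u^n\rangle$-orbit in $Y_u$. So the sets $\varphi(Y_u)$ have uniformly bounded diameter.

Extend $\varphi$ to $\dot X$ by sending the open cone over $Y_u$ to the centre of the rotation $h(u)$. This centre is the barycentre of an $h(u)$-orbit in $\varphi(Y_u)$, so it lies within uniformly bounded distance of all points of $\varphi(Y_u)$. The extension is equivariant, and it is coarsely Lipschitz by Lemma~\ref{l:extend}. Being $K$-invariant, it descends to a coarsely Lipschitz equivariant map $\bar\varphi\colon\bar X\to\R^2$.

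\subsection{Lifting isometries}

Depth is $K$-invariant, so it is defined on $\bar X$. An element of $G$ that moves a point of $Z(Y_u)$ by less than its depth preserves that open cone, and so lies in $E_u$. Consequently, if $\bar g$ moves the image of that point by less than its depth, then $\bar g$ lies in the image of $E_u$. An element of $\bar G$ lies in the image of a cone group exactly when it fixes the image of an apex.

A path in $\bar X$ of depth at most $2d_1$ lifts to $\dot X$, starting from any lift of its initial point, by the last part of Theorem~\ref{thm:sc}.

\begin{lemma}\label{l:lift}
Let $\sigma$ be a path in $\dot X$ of depth at most $2d_1$, starting at $x$. Suppose that $\bar g$ moves every point of the image of $\sigma$ at most $d_1$. Then $\bar g$ has a preimage $g$ with $|x-gx|<\rho/50$. Any such $g$ moves the points of $\sigma$ at most $d_1$ in $\dot X$, and moves their radial projections at most $d_2$ in $X'$.
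\end{lemma}

\begin{proof}
The preimage exists by the definition of the quotient metric, since $d_1<\rho/50$. If $|p-x|\leq\rho/100$, then both $p$ and $gp$ lie in $B(x,\rho/20)$, so $|p-gp|=|\bar p-\bar g\bar p|$. For $p$ on $\sigma$ this is at most $d_1$. We may therefore replace $x$ by $p$ and continue along $\sigma$. The radial projections are moved at most $5d_1$ in $\dot X$, and hence at most $d_2$ in $X'$ by \eqref{eq:sinh}.
\end{proof}

\begin{lemma}\label{l:short}
If $\ell(\bar g)\leq\delta$ and $\bar g$ is not in the image of a cone group, then $\bar g$ has a preimage $g$ with $\ell'(g)\leq d_2$.
\end{lemma}

\begin{proof}
By (H1), $\bar g$ moves some point at most $d_1$. This point has depth at most $d_1$, so Lemma~\ref{l:lift} applies to a constant path.
\end{proof}

\begin{lemma}\label{l:survive}
If $g\in G$ lies in no cone group and $0<\ell'(g)\leq d_2$, then $\ell(\bar g)\geq\kappa\,\ell'(g)$.
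\end{lemma}

\begin{proof}
Let $b\colon X'\to\R$ be the projection to $L_g$. For $u\in\mathcal U$, the set $b(Y_u)$ has diameter at most $d_3$. Otherwise (H6) gives two points of $L_g$ at distance at least $1+2c(d_2+1)$ lying within $c\lambda\delta$ of $Y_u$. Both $g$ and $u$ move these points at most $d_2+1$. By $(*)$ they commute, so $g\in E_u$, which is excluded.

Extend $b$ to each open cone by any one of its values on the base. By Lemma~\ref{l:extend},
$$|b(p)-b(q)|\leq d_4(|p-q|_{\dot X}+1).$$
Together with (H6), this shows that the stable translation length of $g$ on $\dot X$ is at least $\ell'(g)/d_4$.

Put $k=\lceil1/\ell'(g)\rceil$ and $f=g^k$, so that $1\leq\ell'(f)\leq d_2+1$. Choose $x\in L_g$, and let $a_j=|x-f^{2^j}x|_{\dot X}$. Then
$$2^j/d_4\leq a_j\leq2^j(d_2+2).$$
If $a_{j+1}\leq a_j+3\delta$ for all $j<J$, then $2^J/d_4\leq d_2+2+3\delta J$, contrary to the choice of $J$. So $a_{j+1}>a_j+3\delta$ for some $j<J$.

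Both of these distances are at most $\rho/100$, so they are unchanged in $\bar X$. Now (H1) gives $\ell(\bar f^{\,2^j})\geq\delta$. Since $k\leq(d_2+1)/\ell'(g)$, we obtain $\ell(\bar g)\geq\delta/(2^Jk)\geq\kappa\,\ell'(g)$.
\end{proof}

\subsection{The three conditions}

\textit{Condition (M1).} Let $\bar g,\bar g'$ move $\bar x$ and $\bar y$ at most $c\delta$, where $|\bar x-\bar y|\geq A$. By (H2), they move all points of $[\bar x,\bar y]$ at most $d_1$. If one of these points has depth greater than $d_1$, then both elements lie in the image of one cone group, which is abelian.

Otherwise, lift the path and apply Lemma~\ref{l:lift}. We obtain preimages $g,g'$ that move two points of $X'$ at most $d_2$, and these points are at distance at least $A-2d_1\geq1+2cd_2$. By $(*)$, the preimages commute.

\medskip
\textit{Condition (M3).} Let $\bar g$ be loxodromic, with $\bar h(\bar g)$ of order $n\geq N$. If $\ell(\bar g)>\delta$, then $\ell(\bar g^n)>N\delta\geq T$.

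Otherwise, since $\bar g$ fixes no point, Lemma~\ref{l:short} gives a preimage $g$ that lies in no cone group and has $\ell'(g)\leq d_2$. It is loxodromic because $\bar g$ is. As $g\notin\mathcal U$, we have $\ell(g^n)>T'$. Lemma~\ref{l:survive} now gives $\ell(\bar g^n)\geq\kappa\lambda T'=T$.

\medskip
\textit{Condition (M2).} Let $\bar g\neq1$ be non-loxodromic. If it has a preimage in a cone group $E_u$, then this preimage is not in $H_u$, and $\bar h(\bar g)$ is a non-trivial rotation by Lemma~\ref{l:axis}(a). If not, then Lemmas~\ref{l:short} and~\ref{l:survive} give a non-loxodromic preimage, and the same conclusion follows from (M2) for $G$.

Suppose now that some $\Fix(\bar g,d)$ is unbounded. By (H3), the set $F=\Fix(\bar g,c\delta)$ is unbounded too. By (H2), any two points of $F$ are joined by a path in $\Fix(\bar g,d_1)$. There are two cases.

\smallskip
(i) \textit{The element $\bar g$ is not in the image of a cone group.} Then all these paths have depth at most $d_1$. Fix a lift $x$ of a point of $F$, and a preimage $g$ with $|x-gx|<\rho/50$. Apply Lemma~\ref{l:lift} to the lifts starting at $x$ of paths to all other points of $F$. It shows that $g$ moves an unbounded subset of $X'$ at most $d_2$. So $g$ is loxodromic by (M2), and $\ell'(g)\leq d_2$. By Lemma~\ref{l:survive}, $\bar g$ is loxodromic, a contradiction.

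\smallskip
(ii) \textit{The element $\bar g$ fixes the image $\bar v$ of the apex of $Z(Y_u)$.} Take $\bar y\in F$ with $|\bar v-\bar y|>\rho$, and a path from $\bar v$ to $\bar y$ in $\Fix(\bar g,d_1)$. Let $\bar p$ be its last point at distance $\rho-2d_1$ from $\bar v$. Follow the path from $\bar p$ until it reaches either $\bar y$ or another point of depth $2d_1$. Lift this part of the path, starting in $Z(Y_u)$, and let $g$ be given by Lemma~\ref{l:lift}. The initial point has depth $2d_1$ and is moved at most $d_1$, so $g\in E_u$.

If the lift ended at a point of depth $2d_1$ in a cone $Z(Y_{u'})$, we would also have $g\in E_{u'}$. Since $g\neq1$, Lemma~\ref{l:axis}(a) would give $Y_{u'}=Y_u$, contrary to the choice of $\bar p$. So the lift ends over $\bar y$.

Thus $\bar y$ lies within $2d_1$ of the image of the subset $\Fix(g,d_2)$ of $X'$, for some preimage $g\in E_u$ of $\bar g$ with $\ell'(g)\leq d_2$. Two such preimages differ by an element of $H_u$, so there are only finitely many of them by Lemma~\ref{l:axis}(b). For each of them, $\Fix(g,d_2)$ lies within bounded distance of $Y_u$ by (H4). The image of $Y_u$ lies within $\rho$ of $\bar v$. Hence $F$ is bounded, a contradiction.

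\smallskip
This proves Proposition~\ref{p:step}. \qed

\section{Lifting a tiling to a hyperbolic space}\label{s:tilings}

We can now prove Theorem~\ref{thm:main}. Suppose that a $\theta$-regular tiling is given, with constant $M$, in which every tile has a rotational symmetry of some order at least $N$.

Call a point a \textit{vertex} if it lies in at least three tiles. Three tiles have at most two common points, since $K_{3,3}$ is not planar. So the vertices are locally finite, and they divide the union $\Sigma$ of the tile boundaries into edges. This gives a cell decomposition of the plane whose $2$-cells are the tiles; cf.\ \cite{GS}. Take a vertex as the base point $o$ of Section~\ref{s:first}.

Every sub-arc of a tile boundary, including the whole boundary traversed once, can be cut into at most $P=2M(M+1)$ arcs that are $\theta$-flat and have diameter at most $1$. Sending an edge loop to the corresponding reduced path defines a homomorphism
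$$\pi_1(\Sigma,o)\longrightarrow\ker h_0\subset G_0 .$$

Choose $k$ with $2^{-k}P<T$. Start from the model of Proposition~\ref{p:first} and apply Proposition~\ref{p:step} $k$ times. We obtain a model $(G_k,X_k,h_k,\varphi_k)$ and an equivariant $2^{-k}$-Lipschitz map $X_0\to X_k$.

\begin{lemma}\label{l:dies}
The image of $\pi_1(\Sigma,o)$ in $G_k$ is trivial.
\end{lemma}

\begin{proof}
The plane is simply connected. So $\pi_1(\Sigma,o)$ is generated by the loops $\alpha\,\partial\tau\,\alpha^{-1}$, where $\tau$ is a tile, $\alpha$ is an edge path from $o$ to a vertex $p$ of $\tau$, and $\partial\tau$ is the boundary loop based at $p$.

Let $\tau$ be $n$-fold symmetric with $n\geq N$. The corresponding cyclic group acts freely on $\partial\tau$ and preserves its orientation. Hence it has a generator $r$ such that
$$\partial\tau=\beta\; r(\beta)\cdots r^{n-1}(\beta),$$
where $\beta$ is the boundary arc from $p$ to $r(p)$. In $G_0$, put $w=(\alpha\,\beta\, r(\alpha)^{-1},\,r)$. Then
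$$w^n=(\alpha\,\partial\tau\,\alpha^{-1},\,1).$$
This element moves the vertex $\alpha$ of $X_0$ at most $P$. Therefore $\ell(w^n)\leq2^{-k}P<T$ on $X_k$.

Since $h_k(w)=r$ has order $n\geq N$, condition (M3) shows that $w$ is not loxodromic on $X_k$. Neither is $w^n$. As $h_k(w^n)=1$, condition (M2) gives $w^n=1$ in $G_k$.
\end{proof}

For a vertex $v$ of $\Sigma$, choose an edge path from $o$ to $v$. Its reduction is a vertex of $X_0$; let $\Phi(v)$ be the image of this vertex in $X_k$. By Lemma~\ref{l:dies}, $\Phi(v)$ does not depend on the path. We have $\varphi_k(\Phi(v))=v$, and $|\Phi(v)-\Phi(v')|\leq P$ whenever $v$ and $v'$ belong to one tile.

For $x\in\R^2$, choose a tile containing $x$ and a vertex $v$ of this tile, and put $\Psi(x)=\Phi(v)$. A straight segment of length at most $1$ meets at most $M$ tiles, and two tiles that intersect share a vertex. Hence $|\Psi(x)-\Psi(y)|\leq MP$ whenever $|x-y|\leq1$. So $\Psi$ is coarsely Lipschitz.

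On the other hand, $|\varphi_k(\Psi(x))-x|\leq M$ for all $x$, and $\varphi_k$ is coarsely Lipschitz. Thus $\Psi\colon\R^2\to X_k$ is a quasi-isometric embedding. By the stability of quasi-geodesics in the hyperbolic space $X_k$, all Euclidean triangles would then be uniformly thin. This contradiction proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:finite}. \qed

\section{Rough boundaries and small orders}

The flatness assumption can be dropped when the tiles meet side to side. Suppose that the boundary of each tile carries at most $M$ marked points, forming a set invariant under its rotation and containing all its vertices. Suppose also that a point marked in one tile is marked in every tile containing it. Replace each boundary arc between consecutive marked points by its chord. The argument of Section~\ref{s:tilings} never uses that the paths assigned to the edges are embedded, so it applies to these polygonal paths as well. Hence Theorem~\ref{thm:main} holds for such tilings with arbitrary Jordan boundaries, provided that the bounds on the diameters and on the number of tiles meeting a unit disc are kept.

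For general rough boundaries our argument gives no uniform bound $P$.

\begin{quest}
Does Theorem~\ref{thm:finite} hold for arbitrary topological discs, with no condition on their boundaries?
\end{quest}

The size of $N$ is dictated by the small cancellation theorem, and the method does not reach small exponents. We therefore leave the remaining part of Question~\ref{q:main} open.

\begin{quest}
Can one take $N=7$ in Theorem~\ref{thm:finite}? Does any finite set of five-fold symmetric polygons tile the plane?
\end{quest}

\end{document}
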